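\documentclass[11pt, reqno]{amsart}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}
\usepackage[letterpaper, margin=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsfonts}

\allowdisplaybreaks

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\js}[2]{\left(\frac{#1}{#2}\right)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Enumeration of primes in small space]{Enumeration of primes in linear time\\ and small space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{MSC 2020: 11Y16, 11Y11}

\begin{abstract}
We construct, in sublinear time, small sets of witnesses which serve for all integers up to $N$ at once. As an application, we prove that for every $\varepsilon>0$ the primes up to $N$ can be listed deterministically in time $O_\varepsilon(N)$ and space $O(N^\varepsilon)$. The best exponent previously known was $1/3$. We also prove that they can be listed in time $O(N\log N)$ with only $O(\log N)$ bits of memory. Both results are unconditional.
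\end{abstract}

\maketitle

\section{Introduction}\label{sec.Intro}
The sieve of Eratosthenes finds the primes up to $N$ in nearly linear time, and its segmented form \cite{BaysHuds1977} does so in space about $N^{1/2}$. Testing the integers one at a time \cite{AgraKayaSaxe2004} needs almost no memory, but it is slower by a large power of $\log N$. It is natural to ask how little memory suffices if one insists on the speed of a sieve. Here we show that any positive power of $N$ is enough. As is customary for this problem, time means the number of operations on words of $O(\log N)$ bits, and space means the number of bits of memory, not counting the output.

Galway \cite{Galw2000}, starting from the sieve of Atkin and Bernstein \cite{AtkiBern2004}, obtained time $O(N)$ with space about $N^{1/3}$. In \cite{Galw2004} he also gave a hybrid method whose space is conjecturally about $N^{1/4}$. Helfgott \cite{Helf2020} carried out the sieve of Eratosthenes itself in time $O(N\log N)$ and space $O(N^{1/3}(\log N)^{2/3})$. To our knowledge no exponent below $1/3$ has been proved, even with time $O(N\log N)$ (see the survey in \cite[Section 1]{Harv2026}). Recent algorithms of Harvey \cite{Harv2026} and X.~Chen \cite{Chen2026} are faster, the latter reaching time $O(N/\log N)$, but they use nearly linear space.

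The closest predecessor of our work is the pseudosquares sieve of Sorenson \cite{Sore2006}. Under a conjecture on the growth of pseudosquares it takes time $O(N\log N)$ and space $O(\log^2N)$. The generalized Riemann hypothesis gives a weaker result, with time $O(N\log^2N/\log\log N)$, and the unconditional bounds in \cite{Sore2006} are roughly $N^{1.132}$ for time and $N^{0.132}$ for space. Our main result is the following.

\begin{theorem}\label{thm.Main}
The primes up to $N$ can be listed in increasing order by a deterministic algorithm
\begin{enumerate}
\item[(a)] in time $O(u^4N)$ and space $O(N^{1/u})$, for any integer $1\le u\le(\log N)^{1/4}$, or
\item[(b)] in time $O(N\log N)$ and space $O(\log N)$.
\end{enumerate}
The implied constants are absolute.
\end{theorem}

For fixed $u$, part (a) gives linear time. Part (b) attains Sorenson's conjectured running time without any hypothesis, and it uses only a bounded number of words. Its space bound is optimal, since a machine which prints $\pi(N)$ different numbers must pass through at least $\pi(N)$ different states.

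The proof rests on two constructions of witnesses. To state the first, let $u$ be as in part (a) and put
\[K=\lfloor N^{1/(12u)}\rfloor,\qquad y=K^4,\qquad T=(104u)^2,\qquad R=C_0\lceil u^{5/2}\rceil,\]
where $C_0$ is an absolute constant which will be fixed in Section \ref{sec.Prelims}. For $n\ge2$, let $r(n)$ be the least prime $r\ge R$ such that $r\nmid n$ and $n$ has order at least $T$ modulo $r$. If $n$ is prime then every integer $b$ satisfies
\begin{equation}\label{eqn.Cong}
(X+b)^n\equiv X^n+b\pmod{n,\ X^{r(n)}-1}.
\end{equation}

\begin{theorem}\label{thm.Poly}
For large $N$ one can compute, deterministically in time $o(N)$ and space $(\log N)^{O(1)}$, a set $\cB$ of at most $27u$ integers in $[1,K]$ with the following property. Suppose that $n\le N$ is composite, is not a perfect power, has no prime factor $p\le y$, and satisfies $2^{n-1}\equiv1\pmod n$. Then \eqref{eqn.Cong} fails for some $b\in\cB$.
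\end{theorem}

When $u$ is fixed, $r(n)$ is bounded on average over the primes, so this theorem lets us certify a prime at the average cost of a bounded number of modular exponentiations. The second construction concerns Jacobi symbols.

\begin{theorem}\label{thm.Quad}
For large $N$ one can compute, deterministically in time $o(N)$ and space $O(\log N)$, a description of a list $\cA$ of $O(\log N)$ integers in $[1,\sqrt N]$ with the following property. For every odd $q\le N$ which is not a square, there is an $a\in\cA$ with $\js aq\ne1$. The description has $O(\log N)$ bits, and from it one can run through $\cA$ in time and space $O(\log N)$.
\end{theorem}

That small sets of witnesses exist follows from a well known counting argument of Adleman \cite{Adle1978} (see also \cite{AlfoGranPome1994}). The difficulty is to find them in less time than it takes to list the primes. In both constructions, a preliminary test confines the troublesome integers to a sparse union of arithmetic progressions. This union is too large to store, but it can be regenerated so quickly that we can afford to choose the witnesses greedily.

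Our algorithms do not factor the composite numbers, as Helfgott's does, and they are not designed for a single short interval. We make no claim about their performance in practice.

In Section \ref{sec.Prelims} we fix notation and collect the tools that we need. Theorems \ref{thm.Poly} and \ref{thm.Quad} are proved in Sections \ref{sec.Poly} and \ref{sec.Quad}, and Theorem \ref{thm.Main} is deduced from them in Section \ref{sec.Enum}.

\section{Preliminary results}\label{sec.Prelims}

\noindent{\bf Notation:} We put $L=\lceil\log_2N\rceil$. We assume that $N$ exceeds a large absolute constant, since smaller $N$ can be handled by trial division. Estimates written with $O$, $o$ or $\ll$ are uniform in $u$. The letter $p$ always denotes a prime, $\varphi$ is Euler's function, and $\tau$ is the divisor function. A perfect power is an integer $m^e$ with $m,e\ge2$. Our model is the random access machine of \cite{Helf2020,Sore2006}, in which addition, subtraction, multiplication, division with remainder, comparison and memory access take unit time on integers of size $N^{O(1)}$.

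For integers of this size, modular exponentiations and Jacobi symbols can be computed in time and space $O(L)$. Integer roots can be computed by bisection in time $L^{O(1)}$ and space $O(L)$. By \cite{CantKalt1991}, a multiplication in $(\Z/n\Z)[X]/(X^r-1)$ takes time $O(r\log r\log\log r)$, and we will only use the bound $O(r^{6/5})$.

Besides the estimates of Chebyshev and Mertens, we need the following facts. The first three can be found in \cite[Chapters 3 and 9]{MontVaug2007}.
\begin{enumerate}
\item[(F1)] For $2\le y\le N$, there are $O(N/\log y)$ integers up to $N$ with no prime factor $p\le y$.
\item[(F2)] (Brun--Titchmarsh) For $Q\le\sqrt N$, a reduced residue class modulo $Q$ contains $O(N/(\varphi(Q)L))$ primes up to $N$.
\item[(F3)] (P\'olya--Vinogradov) If $\chi$ is a non-principal character modulo $q$ then $\sum_{a\le x}\chi(a)\ll q^{1/2}\log q$.
\item[(F4)] (Burgess \cite{Burg1963}) The same sum is $\ll_\varepsilon x^{1/2}q^{3/16+\varepsilon}$.
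\item[(F5)] There are $O(N/L)$ integers $n\le N$ with $2^{n-1}\equiv1\pmod n$. A much stronger bound for the composite ones is proved in \cite{Pome1981}.
\end{enumerate}

The next lemma is a form of the expander walk method of Ajtai, Koml\'os and Szemer\'edi \cite{AjtaKomlSzem1987}. We will refer to the integer $s$ in it as a seed.

\begin{lemma}\label{lem.Walk}
Let $h,k\ll L$ be positive integers. To each integer $0\le s<2^{2h+51k}$ one can attach a list $A_{h,k}(s)$ of $k+1$ integers in $[1,4^h]$, which can be run through in time $O(h+k)$ and space $O(L)$, so that the following holds. If $B$ is a set of at most $\frac34\cdot4^h$ integers in $[1,4^h]$, then the proportion of $s$ for which $A_{h,k}(s)$ lies in $B$ is at most $(7/8)^k$.
\end{lemma}
\begin{proof}
Identify the integers in $[1,4^h]$ with $(\Z/2^h\Z)^2$. The Margulis--Gabber--Galil graph on this set is $8$-regular, its edges are given by eight explicit affine maps, and its non-trivial eigenvalues have absolute value at most $5\sqrt2$ (see \cite[Theorem 8.2]{HoorLiniWigd2006}). Its $17$th power is $2^{51}$-regular, and after normalization the non-trivial eigenvalues of this power have absolute value at most $\alpha=(5\sqrt2/8)^{17}<1/8$.

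Let $A_{h,k}(s)$ be the walk in the latter graph which uses $2h$ bits of $s$ to choose its first vertex and $51$ further bits for each of its $k$ steps. Each step takes time $O(1)$. By \cite[Theorem 3.6]{HoorLiniWigd2006}, a random walk of $k$ steps stays in a set of density $\beta$ with probability at most $(\beta+\alpha)^k$.
\end{proof}

Now we turn to the parameters of Theorem \ref{thm.Poly}. Since $u\le(\log N)^{1/4}$, the number $K$ eventually exceeds every fixed power of $L$, and
\begin{equation}\label{eqn.NK}
N<(K+1)^{12u}\le K^{13u}.
\end{equation}
Modulo a prime $r$, the number of reduced residue classes of order less than $T$ is
\[\sum_{t\mid r-1,\ t<T}\varphi(t)\le T\tau(r-1)\ll u^2r^{1/5}.\]
We fix the integer $C_0$ so large that this number is at most $(r-1)/2$ whenever $r\ge R$. Let $r_1<r_2<\cdots$ be the primes which are at least $R$, and define $j(n)$ by $r(n)=r_{j(n)}$. Chebyshev's estimates give
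\begin{equation}\label{eqn.rj}
r_j\ll j^2R\ll j^2u^{5/2}.
\end{equation}

\begin{lemma}\label{lem.Index}
For $2\le n\le N$ we have $j(n)\ll L^2$, and hence $r(n)\le L^{O(1)}$. Furthermore,
\[\sum_{y<p\le N}j(p)^3\ll\frac NL.\]
\end{lemma}
\begin{proof}
Each $r_i$ with $i<j(n)$ divides $n\prod_{1\le t<T}(n^t-1)$. This number is at most $N^{T^2}$, so it has at most $T^2L\ll L^2$ prime factors. This proves the first assertion.

Let $J=\lceil6\log_2L\rceil$, and for $0\le j\le J$ put $Q_j=r_1\cdots r_j$. By \eqref{eqn.rj} we have $r_J<y$ and $Q_J\le\sqrt N$. If $p>y$ and $j(p)>j$, then $p$ has order less than $T$ modulo each of $r_1,\ldots,r_j$. It therefore lies in one of at most $2^{-j}\varphi(Q_j)$ reduced residue classes modulo $Q_j$. By (F2) there are $O(2^{-j}N/L)$ such primes up to $N$. It follows that the sum in the lemma is
\[\ll\frac NL\Bigg(\sum_{1\le j\le J}j^32^{-j}+2^{-J}L^6\Bigg)\ll\frac NL.\qedhere\]
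\end{proof}

\section{Witnesses for polynomial congruences}\label{sec.Poly}

In this section we prove Theorem \ref{thm.Poly}. We begin with the counting argument of Agrawal, Kayal and Saxena \cite{AgraKayaSaxe2004}. They take the order of $n$ modulo $r$ to be at least about $\log^2n$, whereas we apply their argument when the order may be bounded. For a randomized test which also uses extension rings to obtain a small probability of error, see \cite{CouvEzomLerc2012}.

\begin{lemma}\label{lem.AKS}
Suppose that $p\mid n$ and that $n$ is not a power of $p$. Let $r\nmid n$ be a prime modulo which $n$ has order at least $T$. Then there are at most $rn^{2/\sqrt T}$ elements $b\in\F_p$ for which $(X+b)^n=X^n+b$ in $\F_p[X]/(X^r-1)$.
\end{lemma}
\begin{proof}
Let $\lambda$ be the number of such $b$. Let $t$ be the order of the subgroup of $(\Z/r\Z)^*$ generated by $n$ and $p$, so that $T\le t<r$. Let $P\subseteq\F_p[X]$ be the set of products of exactly $t$ of the corresponding factors $X+b$, with repetitions allowed. Then
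\[|P|=\binom{\lambda+t-1}{t}\ge(\lambda/t)^t.\]
Let $\zeta$ be a primitive $r$th root of unity in $\overline\F_p$. For $f\in P$ and for any power $\omega$ of $\zeta$ we have $f(\omega)^n=f(\omega^n)$ and $f(\omega)^p=f(\omega^p)$. By iteration,
\begin{equation}\label{eqn.Intro}
f(\zeta)^m=f(\zeta^m)\quad\text{whenever}\quad m=n^ip^j,\quad i,j\ge0.
\end{equation}
If $f,g\in P$ and $f(\zeta)=g(\zeta)$, then $f-g$ vanishes at all $t$ of the points $\zeta^m$. Its degree is less than $t$, so $f=g$. Thus the values $f(\zeta)$ are distinct.

The integers $n^ip^j$ with $0\le i,j\le\sqrt t$ are distinct, and there are more than $t$ of them. Two of them, say $m>m'$, are therefore congruent modulo $r$. By \eqref{eqn.Intro} every value $f(\zeta)$ is a root of $Y^m-Y^{m'}$, so $|P|\le m\le n^{2\sqrt t}$. Comparing the two bounds for $|P|$ gives $\lambda\le tn^{2/\sqrt t}\le rn^{2/\sqrt T}$.
\end{proof}

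Next we locate the integers which have to be excluded, using a classical congruence for pseudoprimes (see \cite{PomeSelfWags1980}). Write $e_p$ for the order of $2$ modulo $p$. Let $\cL$ be the set of pairs $(p,n)$ such that $n$ is not a perfect power and
\[y<p\le\sqrt N,\qquad p<n\le N,\qquad n\equiv p\pmod{pe_p}.\]
Suppose that $n$ satisfies the hypotheses of Theorem \ref{thm.Poly}, and let $p$ be its least prime factor. Then $e_p$ divides both $n-1$ and $p-1$, so $n/p\equiv1\pmod{e_p}$. Therefore $(p,n)\in\cL$.

At most $t$ primes have $e_p=t$, since they all divide $2^t-1$. For integers $x\ge2$ it follows that
\[\sum_{x<p\le2x}\frac1{e_p}\le\sum_{t\le\sqrt x}\frac tt+\frac x{\sqrt x}\le2\sqrt x.\]
Applying this with $x=y,2y,4y,\ldots$, we obtain
\begin{equation}\label{eqn.LSize}
|\cL|\le\sum_{y<p\le\sqrt N}\frac N{pe_p}\le\frac{7N}{\sqrt y}=\frac{7N}{K^2}.
\end{equation}
We can find the primes $p\le\sqrt N$ and the divisors of each $p-1$ by trial division, and so determine $e_p$. We can then step through the corresponding progression, discarding perfect powers. In this way we run through $\cL$ in time
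\begin{equation}\label{eqn.LTime}
\left(N^{3/4}+N/K^2\right)L^{O(1)}
\end{equation}
and space $L^{O(1)}$.

Say that a pair $(p,n)\in\cL$ survives the integer $b$ if \eqref{eqn.Cong} holds. Deciding this takes time and space $L^{O(1)}$, by Lemma \ref{lem.Index}. The integers in $[1,K]$ are distinct modulo $p$, because $p>y\ge K$. By Lemma \ref{lem.AKS} and \eqref{eqn.NK}, the number of them which a given pair survives is at most
\[r(n)N^{2/\sqrt T}\le r(n)K^{1/4}\le K^{1/2}.\]

We start with $\cB=\emptyset$ and repeat the following step $27u$ times. For each $b\in[1,K]$ we run through $\cL$ and count the pairs which survive every element of $\cB\cup\{b\}$. We then add to $\cB$ a value of $b$ for which this count is least. By averaging over $b$, each step multiplies the number of surviving pairs by at most $K^{-1/2}$. Initially there are at most $N<K^{13u}$ pairs, so at the end there are none, and $\cB$ has the required property.

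The space used is $L^{O(1)}$. Since $K\le N^{1/12}$, the bound \eqref{eqn.LTime} shows that the time used is at most
\[27uK\left(N^{3/4}+N/K^2\right)L^{O(1)}\le\left(N^{5/6}+N/K\right)L^{O(1)}=o(N).\]
This proves Theorem \ref{thm.Poly}.

\section{Witnesses for quadratic characters}\label{sec.Quad}

In this section we prove Theorem \ref{thm.Quad}. Put
\[h=\lceil L^{3/4}\rceil\quad\text{and}\quad W=4^h,\]
and call an odd integer $q\le N$ exceptional if $\js aq=1$ for more than $3W/4$ of the integers $a\in[1,W]$. The following moment estimate is in the spirit of Linnik's work on the least quadratic non-residue \cite{Linn1942}.

\begin{lemma}\label{lem.Except}
The number $E$ of exceptional integers is at most $N^{1/2+o(1)}$.
\end{lemma}
\begin{proof}
Choose the integer $\nu$ so that $W^{2\nu}\le N<W^{2\nu+2}$, and note that $1\le\nu\ll L^{1/4}$. If $q$ is exceptional then $\sum_{a\le W}\js aq>W/2$. Therefore
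\[E\left(\frac W2\right)^{2\nu}\le\sum_{\substack{q\le N\\q\text{ odd}}}\Bigg(\sum_{a\le W}\js aq\Bigg)^{2\nu}=\sum_{a_1,\ldots,a_{2\nu}\le W}\ \sum_{\substack{q\le N\\q\text{ odd}}}\js{a_1\cdots a_{2\nu}}q.\]
If $b=a_1\cdots a_{2\nu}$ is not a square, then the last sum over $q$ is a sum of a non-principal character modulo $4b\le4N$. By (F3) it is $O(N^{1/2}L)$.

If $b$ is a square then, by pairing off equal prime factors, we can write
\[a_i=s_i^2\prod_{j\ne i}b_{ij},\]
with positive integers $s_i$ and $b_{ij}=b_{ji}\le W$. Once the $b_{ij}$ are chosen, there are at most $(W/\prod_{j\ne i}b_{ij})^{1/2}$ choices for $s_i$. The number of tuples with square product is therefore at most
\[W^\nu\Bigg(\sum_{d\le W}\frac1d\Bigg)^{\nu(2\nu-1)}\le W^\nu\exp\left(O(L^{1/2}\log L)\right)=W^\nu N^{o(1)}.\]
Combining these estimates gives
\[E\ll4^\nu\left(N^{1/2}L+N^{1+o(1)}W^{-\nu}\right).\]
The lemma follows, since $W^{-\nu}<WN^{-1/2}$ and $4^\nu W=N^{o(1)}$.
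\end{proof}

For a list $\cA$ of integers, write $\cQ(\cA)$ for the set of odd non-squares $q\le N$ which satisfy $\js aq=1$ for all $a\in\cA$. We will enlarge $\cA$ in three stages until $\cQ(\cA)$ is empty. At all times $\cA$ will have $O(L)$ terms, and we will be able to run through it in time and space $O(L)$.

\medskip
\noindent{\bf First stage.} Put $z=\lfloor L/8\rfloor$ and begin with $\cA=(1,2,\ldots,z)$. Let
\[M=4\prod_{p\le z}p\le4^{z+1}\ll N^{1/4}.\]
By quadratic reciprocity, for odd $q$ the symbols $\js pq$ with $p\le z$ depend only on $q$ modulo $M$. Once $q$ is fixed modulo $8$, the condition $\js pq=1$ for an odd prime $p$ restricts $q$ to $(p-1)/2$ classes modulo $p$. Hence $\cQ(\cA)$ lies in at most $2^{-\pi(z)}M$ classes modulo $M$.

To run through $\cQ(\cA)$, now or after $\cA$ has been enlarged, we go through the odd classes modulo $M$ and check the conditions $\js pq=1$ for $p\le z$. In each class which satisfies them, we test every $q\le N$ for membership in $\cQ(\cA)$. We call this procedure a scan. Since $\pi(z)\gg L/\log L$, a scan takes time
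\begin{equation}\label{eqn.Scan}
\left(M+2^{-\pi(z)}N\right)L^{O(1)}\ll N\exp(-L^{9/10})
\end{equation}
and space $O(L)$.

\medskip
\noindent{\bf Second stage.} We repeat the following step $\lceil6L/h\rceil$ times. For each seed $0\le s<2^{53h}$ we use a scan to compute $|\cQ(\cA\cup A_{h,h}(s))|$. We then append to $\cA$ a list $A_{h,h}(s)$ for which this number is least.

Apply Lemma \ref{lem.Walk} to each non-exceptional $q\in\cQ(\cA)$, taking $B$ to be the set of $a\le W$ with $\js aq=1$. Averaging over the seeds shows that the chosen one satisfies
\[|\cQ(\cA\cup A_{h,h}(s))|\le E+(7/8)^h|\cQ(\cA)|.\]
Since $(7/8)^6<1/2$, at the end of this stage we have
\begin{equation}\label{eqn.QSize}
|\cQ(\cA)|\le2E+(7/8)^{6L}N\le N^{1/2+o(1)}.
\end{equation}
The number of scans is $\exp(O(L^{3/4}))$, so by \eqref{eqn.Scan} the time used is $o(N)$. We have added $O(L)$ terms to $\cA$, and they are described by $O(L/h)$ seeds of $53h$ bits each.

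\medskip
\noindent{\bf Third stage.} Put $h'=\lceil L/5\rceil$, $k'=\lfloor L/1020\rfloor$ and $W'=4^{h'}$, so that $N^{2/5}\le W'\ll N^{2/5}$. If $q\le N$ is an odd non-square then $\js\cdot q$ is a non-principal character modulo $q$, and (F4) gives
\[\sum_{a\le W'}\js aq\ll(W')^{1/2}N^{19/100}\le W'N^{-1/100}.\]
In particular $\js aq=1$ for at most $3W'/4$ of the integers $a\le W'$, this time without exceptions.

The number of seeds for the lists $A_{h',k'}(s)$ is $2^{2h'+51k'}\ll N^{9/20}$. We cannot afford a separate scan for each of them, so we use bisection. For an interval $I$ of seeds, let
\[w(I)=\sum_{s\in I}|\cQ(\cA\cup A_{h',k'}(s))|.\]
This can be computed in a single scan, by testing each $q\in\cQ(\cA)$ against every $s\in I$ at the moment when $q$ is found. By \eqref{eqn.QSize}, these tests add only $N^{19/20+o(1)}$ to the time of the scan.

When $I$ is the interval of all seeds, Lemma \ref{lem.Walk} gives
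\[w(I)\le(7/8)^{k'}|\cQ(\cA)|\,|I|.\]
This inequality remains true if we replace $I$ by the half on which $w$ is smaller. After $O(L)$ bisections we reach a single seed $s$, which satisfies
\[|\cQ(\cA\cup A_{h',k'}(s))|\le(7/8)^{k'}|\cQ(\cA)|,\]
and we append $A_{h',k'}(s)$ to $\cA$. After $\lceil6L/k'\rceil=O(1)$ repetitions we have $|\cQ(\cA)|\le(7/8)^{6L}N<1$, so $\cQ(\cA)$ is empty. This stage takes time $o(N)$, and it adds $O(L)$ terms, described by $O(1)$ seeds of $O(L)$ bits each.

\medskip
Every term of $\cA$ is at most $\max\{z,W,W'\}\le\sqrt N$. The description of $\cA$ is the concatenation of the chosen seeds, which we keep in $O(1)$ words. By Lemma \ref{lem.Walk} we can run through $\cA$ in time and space $O(L)$. Apart from the seeds, the construction only stores a bounded number of counters and loop variables of size $N^{O(1)}$, so it uses space $O(L)$. This proves Theorem \ref{thm.Quad}.

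\section{Enumeration of the primes}\label{sec.Enum}

We now deduce Theorem \ref{thm.Main}. Both algorithms examine the integers $n$ in increasing order, and both need to recognize perfect powers. For this we store the least perfect power which is at least $n$, and we recompute it whenever $n$ passes it. This happens $O(\sqrt N)$ times, so the total cost is time $N^{1/2}L^{O(1)}$ and space $O(L)$.

\subsection*{Proof of part (a)} We first compute the set $\cB$ of Theorem \ref{thm.Poly} and a table of the primes $r_j$ with $j\ll L^2$. We also compute, store and print the primes up to $y$.

Next we find the integers in $(y,N]$ with no prime factor $p\le y$, using a segmented sieve with a wheel as in \cite{Prit1983}. Let $z$ be the largest prime for which $M=\prod_{p\le z}p$ is at most $y$, and tabulate the reduced residues modulo $M$. We have $z\gg\log y$, and so $\varphi(M)/M\ll1/\log\log y$.

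We work in consecutive blocks of $\Delta=yM$ integers. In each block we first mark the integers which are coprime to $M$. Then, for each prime $z<p\le y$ and each reduced residue $c$ modulo $M$, we unmark those which are congruent to $pc$ modulo $pM$. The integers which remain marked are exactly those with no prime factor $p\le y$. Since $pM\le\Delta$, the time per block is
\[\ll\Delta+\varphi(M)\sum_{z<p\le y}\frac\Delta{pM}\ll\Delta.\]
As $\Delta\le y^2\le N$, the whole sieve takes time $O(N)$ and space $O(y^2L)$.

After sieving a block, we apply the following tests to each marked $n\in(y,N]$ in it, stopping at the first failure:
\begin{enumerate}
\item[(I)] $n$ is not a perfect power, and $2^{n-1}\equiv1\pmod n$.
\item[(II)] The congruence \eqref{eqn.Cong} holds for all $b\in\cB$.
\end{enumerate}
By Theorem \ref{thm.Poly}, $n$ passes both tests if and only if it is prime, in which case we print it.

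By (F1) there are $O(N/\log y)=O(uN/L)$ marked integers, so test (I) takes total time $O(uN)$. In test (II), finding $r(n)$ takes time $O(j(n)T)$. By \eqref{eqn.rj}, checking the congruences by repeated squaring takes time
\[\ll uL\,r(n)^{6/5}\ll u^4L\,j(n)^3,\]
which dominates. By Lemma \ref{lem.Index}, the total over all primes $n$ is $O(u^4N)$. Every composite $n$ which reaches test (II) occurs in a pair of $\cL$. By \eqref{eqn.LSize} and Lemma \ref{lem.Index}, these contribute at most $NK^{-2}L^{O(1)}=o(N)$. The running time is therefore $O(u^4N)$, and the space used is
\[y^2L^{O(1)}\le N^{2/(3u)}L^{O(1)}\ll N^{1/u}.\]

\subsection*{Proof of part (b)} We use the following variant of the pseudosquares test of Lukes, Patterson and Williams \cite{LukePattWill1996}, in which the small primes are replaced by the list $\cA$ of Theorem \ref{thm.Quad}.

\begin{lemma}\label{lem.Test}
Suppose that $n\in(\sqrt N,N]$ is odd and is not a perfect power. Then $n$ is prime if and only if
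\[a^{(n-1)/2}\equiv\pm1\pmod n\]
for every $a\in\cA$, and the value $-1$ occurs at least once.
\end{lemma}
\begin{proof}
If $n$ is prime then it divides no term of $\cA$, and the conditions follow from Euler's criterion and Theorem \ref{thm.Quad}.

Conversely, suppose that the conditions hold. Write $v(m)$ for the exponent of $2$ in $m$, and put $\sigma=v(n-1)$. Let $p\mid n$, and for $a\in\cA$ let $d_a$ be the order of $a$ modulo $p$. Then $d_a\mid n-1$, so $v(d_a)\le\sigma$. Equality holds precisely when $a^{(n-1)/2}\not\equiv1\pmod p$, that is, when $a^{(n-1)/2}\equiv-1\pmod n$. Since this happens for some $a$, we have $v(p-1)\ge\sigma$.

If $v(p-1)>\sigma$ then every $a\in\cA$ is a non-zero square modulo $p$, which contradicts Theorem \ref{thm.Quad}. Hence $v(p-1)=\sigma$, and so $\js ap=-1$ precisely when $v(d_a)=\sigma$. We conclude that
\[\js ap\equiv a^{(n-1)/2}\pmod n\quad\text{for all}\quad a\in\cA\quad\text{and}\quad p\mid n.\]
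If $n$ had distinct prime factors $p$ and $p'$, then we would have $\js a{pp'}=1$ for all $a\in\cA$. This also contradicts Theorem \ref{thm.Quad}. Thus $n$ is a power of a prime, and therefore it is prime.
\end{proof}

The algorithm first computes the description of $\cA$, and prints the primes up to $\sqrt N$ by trial division. This takes time $o(N)$. For each odd $n\in(\sqrt N,N]$ which is not a perfect power, it then checks whether $2^{n-1}\equiv1\pmod n$. These checks take total time $O(NL)$, and by (F5) only $O(N/L)$ integers pass them. To each of those it applies Lemma \ref{lem.Test}, which requires $O(L)$ modular exponentiations and so takes time $O(L^2)$. The total time is $O(NL)$, and only $O(L)$ bits are stored at any moment. This finishes the proof of Theorem \ref{thm.Main}.

\end{document}
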